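\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\title{The Approximability of Bounded Occurrence\\ Ordering CSPs is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Avg}{\text{\sc Avg}}
\newcommand{\Opt}{\text{\sc Opt}}
\newcommand{\Alg}{\text{\sc Alg}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Frame}{\par\medskip\hrule height 0.8pt\vskip 1.5pt\hrule height 0.4pt\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\begin{document}
\maketitle

\begin{abstract}
No algorithm can tell how well a bounded occurrence ordering CSP can be approximated. Given a Turing machine $M$ and $\delta>0$, we construct a finite set of ordering predicates and an occurrence bound $B$ with the following properties. If $M$ runs forever, then every instance in which each variable occurs at most $B$ times is satisfiable and can be solved in polynomial time. If $M$ halts, then it is NP-hard to satisfy more than a $\delta$ fraction of the constraints of such an instance, even when it is satisfiable. The same theorem holds for Boolean CSPs.

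Hence, unless $\mathrm{P}=\mathrm{NP}$, the optimal approximation ratio of a bounded occurrence CSP cannot be computed within any constant factor. This rules out an effective analogue, for bounded occurrence instances, of the characterizations of Raghavendra (2008) and of Guruswami, H{\aa}stad, Manokaran, Raghavendra and Charikar (2011). The proof amplifies the gap in the undecidability theorem that refuted the Aldous--Lyons conjecture.
\end{abstract}

\section{Introduction}

\textbf{Overview.}
An \emph{ordering predicate} of arity $k$ accepts or rejects $k$ variables according to their relative order. A \emph{Boolean predicate} accepts or rejects $k$ bits. A \emph{language} $\Gamma$ is a finite set of predicates of one of these two kinds. An instance over $\Gamma$ is a list $\calC$ of constraints, each of which applies a predicate from $\Gamma$ to distinct variables. We look for an ordering (or a Boolean assignment) that satisfies as many constraints as possible. We write $\Opt$, $\Avg$ and $\Alg$ for the optimal value, the mean value of a random solution, and the value found by an algorithm.

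When variables may occur any number of times, the approximability of these problems is understood. Under the Unique Games Conjecture, Guruswami et al.\ (2011) proved that a random ordering gives the best possible ratio for every ordering CSP. Under the same conjecture, Raghavendra (2008) proved that the best ratio for a CSP over a finite domain is the integrality gap of a canonical semidefinite program, and Raghavendra and Steurer (2009) showed how to compute this gap to any precision. A proof of the conjecture has recently been released (OpenAI 2026). In both settings, then, the optimal ratio can be computed from the language.

An instance is \emph{$B$-bounded} if each variable occurs in at most $B$ constraints. Such instances admit better algorithms. One can beat the random solution for Maximum Acyclic Subgraph (Berger and Shor 1990), for all CSPs over a finite domain (H{\aa}stad 2000), and for ordering CSPs of arity three (Guruswami and Zhou 2012). Makarychev (2013) settled the case of ordering CSPs of every arity $k$ by showing that local search achieves, in expectation,
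\begin{equation}\label{eq:adv}
\Alg\geq \Avg+\alpha\,(\Opt-\Avg)
\end{equation}
with $\alpha=\Omega_k(B^{-(k+2)})$. He left open whether this guarantee is optimal. Much work has gone into finding the right guarantee for particular problems. Examples include Max $k$XOR (Trevisan 2001; Barak et al.\ 2015), and Max Cut and other Boolean 2-CSPs (Feige, Karpinski and Langberg 2002; Ghoshal et al.\ 2026; Buhai et al.\ 2026). Behind these results is a general question: \emph{given $\Gamma$ and $B$, what is the best possible guarantee?}

There are three standard ways to measure it. Let $\rho(\Gamma,B)$ be the supremum of the approximation ratios of polynomial-time algorithms on $B$-bounded instances over $\Gamma$. Let $\alpha(\Gamma,B)$ be the supremum of the numbers $\alpha\leq 1$ for which such an algorithm achieves~(\ref{eq:adv}). Finally, let $\beta(\Gamma,B)$ be the infimum of $\Opt/|\calC|$ over these instances, that is, the fraction of constraints that can always be satisfied.

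\medskip
\textbf{Our results.}
We show that the question has no algorithmic answer, even a very rough one. For every fixed $\delta\in(0,1)$, no algorithm that reads $\Gamma$ and $B$ can separate the following two cases (Theorem~\ref{thm:main}).
\begin{itemize}
\item Every $B$-bounded instance over $\Gamma$ is satisfiable, and a satisfying solution can be found in polynomial time.
\item It is NP-hard to distinguish satisfiable $B$-bounded instances over $\Gamma$ from those with $\Opt\leq\delta|\calC|$.
\end{itemize}
This holds both for ordering languages and for Boolean languages. It follows that $\beta(\Gamma,B)$ cannot be computed within any constant factor, or within any fixed additive error smaller than $1/2$. Unless $\mathrm{P}=\mathrm{NP}$, the same is true of $\rho(\Gamma,B)$ and $\alpha(\Gamma,B)$. The proof does not use the Unique Games Conjecture.

The closest earlier result is the theorem of Bowen, Chapman, Lubotzky and Vidick (2024) and Bowen, Chapman and Vidick (2025), which builds on $\mathrm{MIP}^*=\mathrm{RE}$ (Ji et al.\ 2020). It concerns local tests on finite graphs, and we use it as a black box. Undecidable questions about locally checkable labelings go back to Naor and Stockmeyer (1995). The jump from ``always satisfiable'' to ``NP-hard'' was studied for bounded occurrence $k$-SAT by Kratochv\'{\i}l, Savick\'y and Tuza (1993). Our theorem shows that, for general languages, one cannot compute the largest $B$ for which all instances are satisfiable.

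\medskip
\textbf{Techniques.}
The theorem of Bowen et al.\ turns a machine $M$ into a local rule for edge-labeled graphs. If $M$ halts, some finite graph obeys the rule everywhere. Otherwise, every finite graph breaks it at a small fraction $\lambda(M)$ of its vertices.

In our CSP, each constraint arranges its variables in the shape of a large ball that obeys the rule. Two constraints \emph{meet} if their balls fit together. A constraint can be satisfied by taking part in a solution of a Label Cover instance. It can also be satisfied by showing that it meets other constraints in only a few directions, where each meeting is charged to one of the two participants. If $M$ halts, there are instances in which all the balls fit together. The second option is then rarely available, and the problem is hard. If $M$ does not halt, we prove that every set of constraints has a member that meets the others in few directions. We can then satisfy all constraints by removing them one at a time.

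To find this member, we glue the balls into a graph. This graph must expand, since a set with a small boundary would give a finite graph that breaks the rule too rarely. A long random walk is therefore unlikely to end at the center of a ball. This turns the tiny gap $\lambda(M)$ into the gap between $1$ and $\delta$. The use of walks is in the spirit of Kesten (1959) and of the gap amplification of Dinur (2007).

One difficulty remains. The construction uses a large alphabet, whose symbols must be encoded by groups of variables, and an arbitrary instance may split and scramble these groups. We handle this with a random code that combines ideas from superimposed codes (Kautz and Singleton 1964) and non-malleable codes (Dziembowski, Pietrzak and Wichs 2010).

\section{Preliminaries}

\textbf{Finite actions.}
Let $S$ be a nonempty finite set. Denote by $W_j$ the set of elements of length at most $j$ in the free group on $S$, and by $e$ the identity. A \emph{finite action} is a nonempty finite set $X$ with a permutation $x\mapsto xs$ for each $s\in S$. It defines $xw$ for every word $w$. Given an integer $r\geq1$ and a family $\calG$ of subsets of $W_r$, we call $x\in X$ \emph{good} if $\{g\in W_r: xg=x\}\in\calG$.

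\begin{theorem}[Bowen, Chapman, Lubotzky and Vidick 2024; Bowen, Chapman and Vidick 2025]\label{thm:AL}
There is an algorithm that, given a Turing machine $M$, outputs $S$, $r$, $\calG$ and a rational $\lambda\in(0,1)$ such that:
\begin{enumerate}
\item[(a)] if $M$ halts, then there is a finite action all of whose elements are good;
\item[(b)] if $M$ does not halt, then in every finite action at least a $\lambda$ fraction of the elements are not good.
\end{enumerate}
\end{theorem}

In the terminology of these papers, the algorithm outputs a \emph{subgroup test}. The test has a perfect finitely described strategy if $M$ halts. Otherwise its sofic value is at most $1-\lambda$, for an explicit $\lambda=\lambda(M)$. To obtain the form above, let $r$ bound the lengths of the words in the test, and call $x$ good if its stabilizer passes every challenge of positive probability.

\medskip
\textbf{Label Cover.}
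An instance consists of a bipartite graph $(A,A',E)$, an alphabet $\Sigma$, and a map $\pi_{aa'}:\Sigma\to\Sigma$ for each edge. An assignment $\sigma:A\cup A'\to\Sigma$ satisfies the edge $aa'$ if $\pi_{aa'}(\sigma(a))=\sigma(a')$. We use the following standard consequence of the PCP and parallel repetition theorems.

\begin{theorem}[Arora et al.\ 1998; Raz 1998; Feige 1998]\label{thm:LC}
Given a rational $\eta>0$, one can compute $\Sigma$, $d$ and $d'$ such that the following problem is NP-hard. The input is a Label Cover instance with alphabet $\Sigma$, all degrees in $A$ equal to $d$, and all degrees in $A'$ equal to $d'$. The task is to decide whether all edges can be satisfied or at most an $\eta$ fraction of them can.
\end{theorem}

\textbf{Local Lemma.}
We use a special case of the deterministic algorithm of Moser and Tardos (2010). Consider independent uniform variables over a domain of constant size, and bad events that each depend on a constant number of them. Suppose that each event has probability at most $p$ and shares variables with at most $\Delta$ other events, where $\Delta$ is a constant and $6p(\Delta+1)\leq1$. Then values that avoid all bad events exist and can be found in polynomial time.

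\medskip
\textbf{Labeling systems.}
We first construct a problem of the following form. A \emph{labeling system} has $q$ \emph{slots}, a finite set of \emph{types}, and a finite set of \emph{labels} for each type. A pair (label, slot) is called a \emph{message}. The system also specifies a reflexive and symmetric relation on messages, called \emph{compatibility}.

A \emph{network} is a nonempty finite set of \emph{nodes}. Each node has a type and holds $q$ distinct \emph{points}, one in each slot. The network is \emph{$B$-bounded} if each point is held by at most $B$ nodes. A \emph{valid labeling} of a set $U$ of nodes gives each $u\in U$ a label $\ell_u$ of its type, subject to one condition. Whenever two distinct nodes $u,v\in U$ hold the same point, in slots $i$ and $i'$, the messages $(\ell_u,i)$ and $(\ell_v,i')$ must be compatible. The \emph{value} of the network is the largest fraction of its nodes that form a set with a valid labeling.

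\medskip
\textbf{Views.}
Fix $S,r,\calG$ and integers $R\geq1$ and $L\geq R+r$. A function $\nu$ from $W_L$ to an arbitrary set is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\nu(w)=\nu(w')$ implies $\nu(wg)=\nu(w'g)$ whenever $wg,w'g\in W_L$;
\item[(A2)] $\{g\in W_r:\nu(wg)=\nu(w)\}\in\calG$ for every $w\in W_{L-r}$.
\end{enumerate}
Admissibility depends only on which values of $\nu$ are equal. For $w\in W_R$, we say that $\nu$ \emph{meets} $\nu'$ \emph{in direction} $w$ if
$$\nu(wg)=\nu'(g)\quad\text{for all $g$ such that } g,\,wg\in W_L.$$
In this case $\nu'$ meets $\nu$ in direction $w^{-1}$.

Let $\mu$ be the distribution on $W_R$ of the product of $R$ independent steps. Each step equals $e$ with probability $1/2$ and is otherwise uniform in $S\cup S^{-1}$. Note that $\mu(w)=\mu(w^{-1})$.

\section{Reduction}

The reduction relies on Theorems~\ref{thm:views} and~\ref{thm:encode}. They are proved in the next two sections, independently of this one.

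\Frame
\noindent\textbf{Construction of the Language}

\medskip
\noindent\textbf{Input:} a Turing machine $M$ and a rational $\delta\in(0,1)$.

\noindent\textbf{Output:} a language $\Gamma$ and an integer $B$.

\begin{enumerate}
\item \emph{Parameters.} Let $\eta=\delta/6$. Take $S,r,\calG,\lambda$ from Theorem~\ref{thm:AL}, take $\Sigma,d,d'$ from Theorem~\ref{thm:LC}, and take $R,L$ from Theorem~\ref{thm:views}. Set
$$C=|W_{2L}|,\qquad K=\max\{C,\,d',\,\lceil1/\eta\rceil\},\qquad B=2K,\qquad q=C+K+d.$$

\item \emph{Slots and types.} There are $C$ \emph{ball slots}, $K$ \emph{clique slots} and $d$ \emph{game slots}. The slots of each kind are numbered from $1$. A type consists of an admissible function $c:W_L\to[C]$ and a map $\pi_i:\Sigma\to\Sigma$ for each game slot $i$.

\item \emph{Directions.} The directions are the words $w\in W_R$ and the numbers $j\in[K]$. Their opposites are $\bar w=w^{-1}$ and $\bar\jmath=K+1-j$. A set $O$ of directions is \emph{light} if
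$$\mu(O\cap W_R)\leq\eta\qquad\text{or}\qquad|O\cap[K]|\leq\eta K.$$

\item \emph{Meetings.} A \emph{filled type} is a type together with an object in each slot. Its \emph{center} is the object in ball slot $c(e)$. Its \emph{view} is the admissible function
$$\nu(w)=\big(c(w),\ \text{the object in ball slot }c(w)\big).$$
A filled type $F$ \emph{meets} $F'$ in direction $w\in W_R$ if their views do. It meets $F'$ in direction $j\in[K]$ if clique slot $j$ of $F$ contains the center of $F'$, and clique slot $\bar\jmath$ of $F'$ contains the center of $F$.

\item \emph{Labels.} A label consists of its type, an \emph{identifier} $\tau(i)\in[q^2B^2+1]$ in each slot $i$, a set $O$ of directions, and an \emph{answer} $\sigma\in\Sigma\cup\{*\}$. We regard a label as a type filled with identifiers. We require that $O$ contain every direction in which the label meets itself. We also require that $O$ be light if $\sigma=*$.

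\item \emph{Compatibility.} Messages $(\ell,i)$ and $(\ell',i')$ are compatible if the following rules hold, where primes mark the components of $\ell'$.
\begin{enumerate}
\item[(R1)] $\tau(i)=\tau'(i')$.
\item[(R2)] If $\ell$ meets $\ell'$ in a direction $\omega$, then $\omega\in O$ or $\bar\omega\in O'$.
\item[(R3)] If $i,i'$ are game slots and $\sigma,\sigma'\in\Sigma$, then $\pi_i(\sigma)=\pi'_{i'}(\sigma')$.
\end{enumerate}

\item Return $B$ and the language $\Gamma$ that Theorem~\ref{thm:encode} gives for this labeling system.
\end{enumerate}
\Frame

If $F$ meets $F'$ in direction $\omega$, then $F'$ meets $F$ in direction $\bar\omega$. So compatibility is symmetric, and step 5 makes it reflexive. A node of a network is a type filled with points, so centers, views and meetings are also defined for nodes. (If there are no types, then $M$ does not halt, by part II below. In this case we return a single predicate that is always true.)

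\begin{theorem}\label{thm:main}
Given $M$ and $\delta$, the construction returns an integer $B$ and an ordering language $\Gamma$ with the following properties.
\begin{enumerate}
\item[I.] If $M$ does not halt, then every $B$-bounded instance over $\Gamma$ is satisfiable, and a satisfying solution can be found in deterministic polynomial time.
\item[II.] If $M$ halts, then it is NP-hard to distinguish satisfiable $B$-bounded instances over $\Gamma$ from $B$-bounded instances with $\Opt\leq\delta|\calC|$.
\end{enumerate}
The same holds with a Boolean language in place of the ordering language.
\end{theorem}

\begin{remark}
In case I, the numbers $\rho(\Gamma,B)$, $\alpha(\Gamma,B)$ and $\beta(\Gamma,B)$ all equal $1$. In case II, we have $\beta(\Gamma,B)\leq\delta$. Moreover, an algorithm that has ratio greater than $\delta$, or achieves~(\ref{eq:adv}) with $\alpha>\delta$, satisfies more than $\delta|\calC|$ constraints of a satisfiable instance. So in case II the other two numbers are also at most $\delta$, unless $\mathrm{P}=\mathrm{NP}$. The claims in the introduction now follow from the undecidability of the halting problem.
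\end{remark}

\begin{proof}
I. Suppose that $M$ does not halt. By Theorem~\ref{thm:encode}(a), it is enough to find, in polynomial time, a valid labeling of all nodes of a given $B$-bounded network.

For a set $U$ of nodes and $u\in U$, let $O(u,U)$ be the set of directions in which $u$ meets some node of $U$, possibly itself. We claim that
\begin{equation}\label{eq:light}
\text{every nonempty set $U$ contains a node $u$ for which $O(u,U)$ is light.}
\end{equation}
We may assume that $|O(u,U)\cap[K]|>\eta K$ for all $u\in U$, since otherwise we are done. Then each $u\in U$ holds more than $\eta K$ points that are centers of nodes of $U$. Each point is held by at most $2K$ nodes. Hence the nodes of $U$ have at least $\eta|U|/2$ distinct centers. Theorem~\ref{thm:views}, applied to their views, gives a node $u$ with $\mu(O(u,U)\cap W_R)\leq\eta$. This proves~(\ref{eq:light}).

We now label the network. First, give every point an identifier in $[q^2B^2+1]$, so that the following holds: whenever nodes $u$ and $v$ (possibly equal) share a point, the distinct points held by $u$ or $v$ have distinct identifiers. Each point must differ from at most $q^2B^2$ others, so a greedy choice works.

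Next, let $U$ be the set of all nodes. While $U$ is nonempty, choose $u$ as in~(\ref{eq:light}) and label it with the identifiers of its points, the set $O_u=O(u,U)$, and the answer $*$. Then remove $u$ from $U$. This takes polynomial time.

Suppose that $u$ and $v$ share a point. By the choice of identifiers, their labels meet in a direction $\omega$ exactly when the nodes do. Taking $u=v$ shows that our labels meet the requirements of step 5. Now let $u\neq v$. Rule (R1) holds by construction, and (R3) is vacuous. For (R2), suppose that $u$ meets $v$ in direction $\omega$. If $u$ was removed first, then $\omega\in O_u$. Otherwise $\bar\omega\in O_v$. So the labeling is valid.

\medskip
II. Suppose that $M$ halts, and fix a finite action $X$ all of whose elements are good. Its size is a constant that depends only on $M$. Greedily choose a coloring $\chi:X\to[C]$ such that $\chi(x)\neq\chi(xw)$ whenever $w\in W_{2L}$ and $xw\neq x$. For $x\in X$ and $w\in W_L$, let $c_x(w)=\chi(xw)$. Then $c_x(w)=c_x(w')$ if and only if $xw=xw'$. It follows that $c_x$ is admissible.

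Given a Label Cover instance from Theorem~\ref{thm:LC}, we build a network with node set $X\times A\times\bbZ_{K+1}$. There is a point $p(x,a,z)$ for each $x\in X$, $a\in A\cup A'$ and $z\in\bbZ_{K+1}$. Let $a'_1,\dots,a'_d$ be the neighbors of $a\in A$. The node $(x,a,z)$ has type $(c_x,\pi_{aa'_1},\dots,\pi_{aa'_d})$, and it holds
\begin{itemize}
\item $p(xw,a,z)$ in ball slot $c_x(w)$, for each $w\in W_L$;
\item $p(x,a,z+j)$ in clique slot $j$;
\item $p(x,a'_i,z)$ in game slot $i$;
\item a new private point in each remaining ball slot.
\end{itemize}
These $q$ points are well defined and distinct. A point $p(x,a,z)$ with $a\in A$ lies in at most $|W_L|\leq K$ ball slots and in $K$ clique slots. Every other point is held by at most $d'\leq K$ nodes. So the network is $B$-bounded. By Theorem~\ref{thm:encode}(b), it suffices to show that its value is $1$ for a satisfiable Label Cover instance, and at most $\delta$ when at most an $\eta$ fraction of the edges can be satisfied.

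Let $\sigma$ satisfy all edges. Give the node $(x,a,z)$ the identifier $1$ in every slot, the set of all directions, and the answer $\sigma(a)$. Rules (R1)--(R3) hold, so the value is $1$.

Now suppose that at most an $\eta$ fraction of the edges can be satisfied. Consider a valid labeling of some set of nodes. If two labeled nodes (possibly equal) meet in a direction $\omega$, then they share a point. By (R1), they give the same identifier to each point that they share, so their labels also meet in direction $\omega$. By (R2), or by step 5 if the nodes are equal,
\begin{equation}\label{eq:charge}
\text{if $u,v$ are labeled and $u$ meets $v$ in direction $\omega$, then $\omega\in O_u$ or $\bar\omega\in O_v$.}
\end{equation}
Every labeled node belongs to at least one of the following three classes.

\emph{Nodes with $\mu(O\cap W_R)\leq\eta$.} Fix $a$ and $z$, and let $H$ be the set of $x\in X$ for which $(x,a,z)$ is in this class. The node $(x,a,z)$ meets $(xw,a,z)$ in direction $w$, for every $w\in W_R$. The map $x\mapsto xw$ is a permutation, and $\mu$ is symmetric. So~(\ref{eq:charge}) gives
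$$\sum_{x\in H}\mu\{w:xw\in H\}\leq2\eta|H|.$$
The left side equals $\langle\one_H,P^R\one_H\rangle$, where $P$ is the transition matrix of one step of the walk on $X$. This matrix is symmetric, stochastic and positive semidefinite. Keeping only the component of $\one_H$ along the constant vector, we get $\langle\one_H,P^R\one_H\rangle\geq|H|^2/|X|$. Hence $|H|\leq2\eta|X|$.

\emph{Nodes with $|O\cap[K]|\leq\eta K$.} Fix $x$ and $a$, and suppose that $n$ of the $K+1$ nodes $(x,a,z)$ are in this class. The node $(x,a,z)$ meets $(x,a,z+j)$ in direction $j$. So~(\ref{eq:charge}) gives $n(n-1)/2\leq\eta Kn$, and therefore $n\leq2\eta K+1\leq3\eta(K+1)$.

\emph{Nodes with an answer in $\Sigma$.} Fix $x$ and $z$, and let $A_0$ be the set of $a\in A$ for which $(x,a,z)$ is in this class. By (R3), the answers of all neighbors in $A_0$ of a vertex $a'\in A'$ project to the same symbol. Assigning this symbol to $a'$, we satisfy every edge incident to $A_0$. All degrees in $A$ are equal, so $|A_0|\leq\eta|A|$.

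In total, at most a $2\eta+3\eta+\eta=\delta$ fraction of the nodes are labeled.
\end{proof}

\section{Theorem~\ref{thm:views}}

\begin{theorem}\label{thm:views}
Given $S$, $r$, $\lambda$ and a rational $\eta\in(0,1)$, one can compute integers $R\geq1$ and $L\geq R+r$ with the following property. Assume that in every finite action at least a $\lambda$ fraction of the elements are not good. Let $U$ be a nonempty finite set, and let $\nu_u$, $u\in U$, be admissible functions on $W_L$. If $\nu_u(e)$ takes at least $\eta|U|/2$ distinct values, then for some $u\in U$,
$$\mu\{w\in W_R:\ \nu_u\text{ meets }\nu_v\text{ in direction $w$ for some }v\in U\}\leq\eta.$$
\end{theorem}

\begin{proof}
Let $h=\lambda/(2|S|\,|W_r|)$. Choose $R$ so that $(1-h^2/4)^R\leq\eta^2/4$, and set
$$m=|W_{R+r}|,\qquad J=\lceil8m^2/\eta\rceil,\qquad L=R+r+J,\qquad N=|U|.$$
We first find a radius at which almost every window of the functions $\nu_u$ has a unique extension. These windows form a graph on which the generators act as partial permutations. We then show that the graph expands, and bound the probability that a random walk ends at a central window.

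\medskip
\emph{Choosing the radius.} For $u\in U$, $w\in W_{R+r}$ and $0\leq t\leq J$, define the \emph{$t$-window}
$$z_t(u,w)=\big(\nu_u(wg)\big)_{g\in W_t}.$$
Let $n_t$ be the number of distinct $t$-windows. Then $n_0\leq\dots\leq n_J\leq mN$, so there is a $t<J$ with $n_{t+1}-n_t\leq\eta N/(8m)$. Fix this $t$ and write $z=z_t$.

Call a $t$-window \emph{ambiguous} if it is the restriction of at least two distinct $(t+1)$-windows. The number of $(t+1)$-windows with an ambiguous restriction is at most $2(n_{t+1}-n_t)\leq\eta N/(4m)$. We will use the following observation twice:
\begin{equation}\label{eq:det}
\text{for $s\in S\cup S^{-1}$ and $w,ws\in W_{R+r}$, the pair $\big(s,z_{t+1}(u,w)\big)$ determines $z(u,ws)$.}
\end{equation}

Choose $U_0\subseteq U$ of size at least $\eta N/2$ on which the values $\nu_u(e)$ are distinct. Call $u\in U_0$ \emph{spoiled} if $z(u,w)$ is ambiguous for some $w\in W_{R+r}$. For a spoiled $u$, take a shortest such reduced word $w$. We claim that the pair $(w,z_{t+1}(u,w))$ determines $u$. If $w\neq e$, then by~(\ref{eq:det}) the pair determines the $t$-window at the longest proper prefix of $w$. That window is not ambiguous, so it determines the $(t+1)$-window at this prefix. Continuing in this way, we recover $z_{t+1}(u,e)$, hence $\nu_u(e)$, and hence $u$. So at most $m\cdot\eta N/(4m)$ elements are spoiled. The set $U_1$ of the remaining elements of $U_0$ satisfies
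$$|U_1|\geq\eta N/4.$$

\emph{The graph.} The vertices are the unambiguous $t$-windows. For $u\in U$, $s\in S$ and $w,ws\in W_{R+r}$, we draw an arc labeled $s$ from $z(u,w)$ to $z(u,ws)$ if both are vertices. Arcs with the same ends and the same label are identified. By~(\ref{eq:det}), each vertex has at most one outgoing and at most one incoming arc with a given label. Thus each $s\in S$ acts as a partial permutation. We write $yg$ for the vertex reached from $y$ along the reduced word $g$, if the path exists. Let
$$I=\{z(u,w):u\in U_1,\ w\in W_R\}.$$
Take $y=z(u,w)$ with $u\in U_1$ and $w\in W_R$, and take $g\in W_r$. Since $u$ is not spoiled, $yg$ is defined and equals $z(u,wg)$. By (A1), we have $yg=y$ if and only if $\nu_u(wg)=\nu_u(w)$. So by (A2),
\begin{equation}\label{eq:good}
\{g\in W_r:yg=y\}\in\calG\qquad\text{for every }y\in I.
\end{equation}

\emph{Expansion.} Let $Y\subseteq I$ be nonempty. Keep the arcs with both ends in $Y$, and complete each partial permutation to a permutation of $Y$. This gives a finite action. If $yg\in Y$ for all $g\in W_r$, then $y$ is good in this action, by~(\ref{eq:good}). Hence at least $\lambda|Y|$ vertices $y\in Y$ can leave $Y$ along a word in $W_r$.

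For each such $y$, take a shortest such word $gs$, where $s\in S\cup S^{-1}$ is its last letter. The last step uses an arc with exactly one end in $Y$, namely $yg$. This arc and the word $g$ determine $y$. So
\begin{equation}\label{eq:expand}
\text{at least }\ \lambda|Y|/|W_r|=2|S|\,h\,|Y|\ \text{ arcs have exactly one end in }Y.
\end{equation}

Let $Q$ be the symmetric matrix indexed by $I$ in which $Q(y,y')$ is the fraction of $s\in S\cup S^{-1}$ with $ys=y'$. We bound its largest eigenvalue $\theta$ by the usual proof of Cheeger's inequality. Take a nonnegative unit eigenvector $f$ for $\theta$, and extend it by zero outside $I$. Every vertex of $I$ has degree $2|S|$, with loops counted twice. Apply~(\ref{eq:expand}) to the level sets of $f^2$, and then use the Cauchy--Schwarz inequality. With sums taken over all arcs $yy'$, we get
$$h\leq\sum\frac{|f(y)^2-f(y')^2|}{2|S|}
\leq\Big(\sum\frac{(f(y)-f(y'))^2}{2|S|}\Big)^{1/2}\Big(\sum\frac{(f(y)+f(y'))^2}{2|S|}\Big)^{1/2}
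\leq\sqrt{2(1-\theta)}.$$
Thus $\theta\leq1-h^2/2$. All eigenvalues of $Q$ are at least $-1$, so the matrix $P=(\mathrm{Id}+Q)/2$ has norm at most $1-h^2/4$.

\medskip
\emph{The walk.} Let $Z_1=\{z(u,e):u\in U_1\}$ and $Z=\{z(v,e):v\in U\}\cap I$. Both sets have at most $N$ elements, and distinct $u\in U_1$ give distinct elements of $Z_1$. For $u\in U_1$, a walk of $R$ steps from $z(u,e)$ never leaves $I$. It ends at $z(u,w)$, where $w$ is the product of the steps. If $\nu_u$ meets some $\nu_v$ in direction $w$, then $z(u,w)=z(v,e)\in Z$. Therefore
$$\sum_{u\in U_1}\mu\{w:\nu_u\text{ meets some }\nu_v\text{ in direction }w\}
\leq\langle\one_{Z_1},P^R\one_Z\rangle\leq\Big(1-\frac{h^2}{4}\Big)^RN\leq\frac{\eta^2N}{4}\leq\eta|U_1|.$$
So some term of the sum is at most $\eta$.
\end{proof}

\section{Theorem~\ref{thm:encode}}

\begin{theorem}\label{thm:encode}
Given a labeling system and an integer $B\geq2$, one can compute an ordering language $\Gamma$ with the following properties. One can also compute a Boolean language with these properties.
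\begin{enumerate}
\item[(a)] Every $B$-bounded instance over $\Gamma$ can be converted to a $B$-bounded network, so that every valid labeling of all its nodes can be converted to a solution that satisfies all constraints.
\item[(b)] Every $B$-bounded network can be converted to a $B$-bounded instance over $\Gamma$ for which $\Opt/|\calC|$ is at most the value of the network. If this value is $1$, then the instance is satisfiable.
\end{enumerate}
For a fixed system and a fixed $B$, all conversions take deterministic polynomial time.
\end{theorem}

We will replace each slot by a bundle of $b$ variables. A node writes a message in a bundle by switching on a set of positions that encodes it. Other bundles may overlap this one in an arbitrary way, and what is written in them must not create a false message. The following lemma provides a code with this property.

Let $\calM$ be the set of messages, and let $D=b^{10}$. A \emph{code} assigns a set $T(\kappa)\subseteq[b]$ to each \emph{index} $\kappa\in\calM\times\bbZ_D$. A \emph{wiring} consists of $n\leq bB$ \emph{writers}. Writer $p$ has a message $m_p$ and a partial injection $\phi_p:[b]\to[b]$, and each $i\in[b]$ lies in the domain of at most $B$ of these maps. Writer $p$ is \emph{aligned} if there are fewer than $b/B$ positions $i$ at which $\phi_p(i)$ is undefined or differs from $i$. For $t\in\bbZ_D^n$, let
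$$Y(t)=\{i\in[b]:\ \phi_p(i)\in T(m_p,t_p)\text{ for some }p\}.$$
We call $t$ \emph{bad} if $T(\kappa)\subseteq Y(t)$ for some index $\kappa$ that is not the index $(m_p,t_p)$ of an aligned writer. Such a $\kappa$ is a \emph{witness} for $t$.

\begin{lemma}\label{lem:code}
Fix $\calM$ and $B$. For every sufficiently large $b$, there is a code such that, for every wiring, at most a $2b^{-5}$ fraction of the vectors $t$ are bad.
\end{lemma}

\begin{proof}
Choose the code at random. For each $\kappa$ and $i$, toss an independent fair coin $(\kappa,i)$ to decide whether $i\in T(\kappa)$. With probability $1-o(1)$, every set $T(\kappa)$ has at least $b/3$ elements.

At most an $n^2/D\leq b^{-5}$ fraction of the vectors $t$ have two equal coordinates. The other vectors split into \emph{lines} $\{t+(j,\dots,j):j\in\bbZ_D\}$. It suffices to show that, with positive probability, no line of any wiring contains more than $b^5$ bad vectors.

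Suppose that some line does. For each bad shift $j$, fix a witness $\kappa_j$, and let $I_j=\{(m_p,t_p+j):p\in[n]\}$. Join two bad shifts $j$ and $j'$ by an edge if $I_j\cap I_{j'}\neq\varnothing$, or $\kappa_j\in I_{j'}$, or $\kappa_{j'}\in I_j$. Every index lies in at most $n$ of the sets $I_j$. So this graph has average degree at most $2(n^2+n)\leq4b^2B^2$. By Tur\'an's theorem, for large $b$ it has an independent set $J$ of size $b$. The sets $I_j$, $j\in J$, are pairwise disjoint. Each $\kappa_j$, $j\in J$, lies either in $I_j$ or outside all these sets.

We take a union bound over the wiring, the vector $t$, the set $J$ and the witnesses. There are $\exp(O(b\log b))$ choices, since the maps $\phi_p$ have at most $bB$ entries in total. Fix one choice. Condition on the sets $T(\kappa)$ with $\kappa\notin\bigcup_{j\in J}I_j$, and assume that each of them has at least $b/3$ elements. Write $Y_j=Y(t+(j,\dots,j))$. The $b$ events $T(\kappa_j)\subseteq Y_j$ now depend on disjoint sets of coins, so they are independent. We bound the probability of each one. Note that the event $i\in Y_j$ depends on at most $B$ coins, and that these sets of coins are disjoint for different $i$.

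If $\kappa_j\notin I_j$, then each $i\in T(\kappa_j)$ is missing from $Y_j$ with probability at least $2^{-B}$, independently. So the probability is at most $(1-2^{-B})^{b/3}$.

If $\kappa_j=(m_p,t_p+j)$, then $p$ is not aligned. Consider the positions $i$ at which $\phi_p(i)$ is undefined or differs from $i$. There are at least $b/B$ of them. For each of them, the coin $(\kappa_j,i)$ is not among those that decide whether $i\in Y_j$. So the event $i\in T(\kappa_j)\setminus Y_j$ has probability at least $2^{-B-1}$. It can share a coin only with the events for the positions $\phi_p(i)$ and $\phi_p^{-1}(i)$. Hence at least $b/(3B)$ of these events are mutually independent, and the probability that $T(\kappa_j)\subseteq Y_j$ is at most $(1-2^{-B-1})^{b/(3B)}$.

In both cases the bound is $\exp(-\Omega(b))$. So all $b$ events occur with probability $\exp(-\Omega(b^2))$, and the union bound tends to zero.
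\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:encode}]
By exhaustive search, find an integer $b$ with $12b^{-5}(b^2B^2+1)\leq1$ and a code as in Lemma~\ref{lem:code}. Say that a set $Y\subseteq[b]$ \emph{carries} a message $m$ if $T(m,t)\subseteq Y$ for some $t\in\bbZ_D$. Say that $Y$ \emph{supports} $m$ if it carries $m$ and every message that it carries is compatible with $m$.

The language has one predicate of arity $qb$ for each type. Its arguments form $q$ \emph{bundles}, one for each slot, and the positions in each bundle are numbered $1,\dots,b$.
\begin{itemize}
\item The Boolean predicate accepts if there is a label $\ell$ of its type such that, for each slot $i$, the set of positions with value $1$ in bundle $i$ supports $(\ell,i)$.
\item The ordering predicate accepts if there is a label $\ell$ of its type such that, for each slot $i$, some final segment of bundle $i$ supports $(\ell,i)$. Here a \emph{final segment} is the set of positions of the $j$ variables of the bundle that come last in the ordering, for some $0\leq j\leq b$.
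\end{itemize}

(a) Consider a $B$-bounded instance. Call two bundles \emph{close} if, as $b$-tuples of variables, they differ in fewer than $b/B$ positions. Take a set of at most $B+1$ bundles that is connected under this relation. A spanning tree of this set has at most $B$ edges, so there is a position at which all these bundles contain the same variable. The variables of a constraint are distinct, so these bundles belong to different constraints. Since the instance is $B$-bounded, there are at most $B$ of them. Thus every connected component consists of at most $B$ bundles, all from different constraints.

The nodes of the network are the constraints, and its points are the components. A constraint holds in slot $i$ the component of its $i$-th bundle. By the previous paragraph, this is a $B$-bounded network.

Suppose that we have a valid labeling of all nodes. It gives each bundle $p$ a message $m_p$, which consists of the label of its constraint and its slot. Choose $t_p\in\bbZ_D$ for every bundle, uniformly and independently. Set a variable to $1$ if it occupies a position in $T(m_p,t_p)$ in some bundle $p$. Set all other variables to $0$.

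Each bundle $p_0$ defines a wiring. The writers are the bundles $p$ that share a variable with $p_0$, including $p_0$ itself. The value $\phi_p(i)$ is the position in $p$ of the $i$-th variable of $p_0$, if $p$ contains this variable. The aligned writers are the bundles close to $p_0$, and $Y(t)$ is the set of positions of $p_0$ with value $1$. The event that the vector $t$ of these writers is bad has probability at most $2b^{-5}$. It shares random variables with at most $b^2B^2$ other such events. By the Local Lemma, we can find values $t_p$ that avoid all these events in polynomial time.

For these values, the set of ones of $p_0$ carries $m_{p_0}$. Every message that it carries is the message of a bundle close to $p_0$. That bundle is $p_0$ itself, or it belongs to another constraint and represents the same point. In both cases its message is compatible with $m_{p_0}$. So the set of ones supports $m_{p_0}$, and all Boolean constraints are satisfied. In the ordering case, take any ordering that puts the variables with value $0$ before those with value $1$. The set of ones of each bundle is then a final segment, so again all constraints are satisfied.

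\medskip
(b) Given a network, create $b$ variables for each point. For each node, apply the predicate of its type to the bundles of its points. This instance is $B$-bounded, and the construction in (a) recovers the original network from it. So the instance is satisfiable if the network has value $1$.

Conversely, take any solution, and let $U$ be the set of nodes whose constraints it satisfies. For each $u\in U$, choose a label $\ell_u$ that makes its predicate accept. Suppose that $u,v\in U$ hold the same point in slots $i$ and $i'$. Then there are sets $Y$ and $Y'$ of positions in the bundle of this point that support $(\ell_u,i)$ and $(\ell_v,i')$, respectively. In the Boolean case they are equal. In the ordering case they are final segments of the same bundle, so one contains the other. The larger set carries both messages and supports one of them. Hence the two messages are compatible. So the labeling of $U$ is valid, and $|U|/|\calC|$ is at most the value of the network.
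\end{proof}

\section{Concluding remarks}

The local search algorithm of Makarychev (2013) gives a positive guarantee in~(\ref{eq:adv}) that depends only on the arity and on $B$. Theorem~\ref{thm:main} shows that no effective analysis of the predicates can sharpen it to within a constant factor of the truth for all languages. For randomized algorithms, this conclusion holds unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The theorem does not preclude sharp results for particular languages, or asymptotic results for a fixed language as $B\to\infty$.

In our construction, the arity and the bound $B$ both depend on $M$ and $\delta$. At least one of them has to grow, since there are only finitely many languages of bounded arity. We do not know whether the theorem holds with $B$ equal to an absolute constant, or for languages that consist of a single predicate.

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
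\item Arora, S., Lund, C., Motwani, R., Sudan, M. and Szegedy, M. (1998). Proof verification and the hardness of approximation problems. \emph{J. ACM} 45.
\item Barak, B., Moitra, A., O'Donnell, R., Raghavendra, P., Regev, O., Steurer, D., Trevisan, L., Vijayaraghavan, A., Witmer, D. and Wright, J. (2015). Beating the random assignment on constraint satisfaction problems of bounded degree. \emph{APPROX}.
\item Berger, B. and Shor, P. (1990). Approximation algorithms for the maximum acyclic subgraph problem. \emph{SODA}.
\item Bowen, L., Chapman, M., Lubotzky, A. and Vidick, T. (2024). The Aldous--Lyons conjecture I: Subgroup tests. arXiv:2408.00110.
\item Bowen, L., Chapman, M. and Vidick, T. (2025). The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.
\item Buhai, R.-D., Ghoshal, S., Huang, N., Kothari, P., Lee, E., Makarychev, K. and Makarychev, Y. (2026). Optimal algorithms and hardness for Max-Cut in bounded degree graphs. arXiv:2610.27216.
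\item Dinur, I. (2007). The PCP theorem by gap amplification. \emph{J. ACM} 54.
\item Dziembowski, S., Pietrzak, K. and Wichs, D. (2010). Non-malleable codes. \emph{ICS}.
\item Feige, U. (1998). A threshold of $\ln n$ for approximating set cover. \emph{J. ACM} 45.
\item Feige, U., Karpinski, M. and Langberg, M. (2002). Improved approximation of Max-Cut on graphs of bounded degree. \emph{J. Algorithms} 43.
\item Ghoshal, S., Huang, N., Lee, E., Makarychev, K. and Makarychev, Y. (2026). Threshold rounding and bounded-degree Boolean MAX 2-CSP. arXiv:2607.11050.
\item Guruswami, V., H{\aa}stad, J., Manokaran, R., Raghavendra, P. and Charikar, M. (2011). Beating the random ordering is hard: Every ordering CSP is approximation resistant. \emph{SIAM J. Comput.} 40.
\item Guruswami, V. and Zhou, Y. (2012). Approximating bounded occurrence ordering CSPs. \emph{APPROX}.
\item H{\aa}stad, J. (2000). On bounded occurrence constraint satisfaction. \emph{Inform. Process. Lett.} 74.
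\item Ji, Z., Natarajan, A., Vidick, T., Wright, J. and Yuen, H. (2020). $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383.
\item Kautz, W. and Singleton, R. (1964). Nonrandom binary superimposed codes. \emph{IEEE Trans. Inform. Theory} 10.
\item Kesten, H. (1959). Symmetric random walks on groups. \emph{Trans. Amer. Math. Soc.} 92.
\item Kratochv\'{\i}l, J., Savick\'y, P. and Tuza, Z. (1993). One more occurrence of variables makes satisfiability jump from trivial to NP-complete. \emph{SIAM J. Comput.} 22.
\item Makarychev, K. (2013). Local search is better than random assignment for bounded occurrence ordering $k$-CSPs. \emph{STACS}. arXiv:1210.1890.
\item Moser, R. and Tardos, G. (2010). A constructive proof of the general Lov\'asz Local Lemma. \emph{J. ACM} 57.
\item Naor, M. and Stockmeyer, L. (1995). What can be computed locally? \emph{SIAM J. Comput.} 24.
\item OpenAI (2026). The Unique Games Theorem. Preprint, github.com/openai/math.
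\item Raghavendra, P. (2008). Optimal algorithms and inapproximability results for every CSP? \emph{STOC}.
\item Raghavendra, P. and Steurer, D. (2009). How to round any CSP. \emph{FOCS}.
\item Raz, R. (1998). A parallel repetition theorem. \emph{SIAM J. Comput.} 27.
\item Trevisan, L. (2001). Non-approximability results for optimization problems on bounded degree instances. \emph{STOC}.
\end{list}}

\end{document}
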